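\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\eE}{\mathsf{e}}
\newcommand{\Tb}{\boldsymbol{T}}
\newcommand{\Hb}{\boldsymbol{H}}
\newcommand{\mb}{\boldsymbol{m}}
\newcommand{\phib}{\boldsymbol{\phi}}
\newcommand{\stan}{\mathsf{W}}
\newcommand{\Ns}{\mathsf{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Central charges and conformal weights\\[0.2cm] of the critical $\boldsymbol{A_{n-1}^{(1)}}$ models}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For $n\ge3$, the critical $A_{n-1}^{(1)}$ vertex models have complex weights, and their Hamiltonians have non-real eigenvalues. We prove that, for every rank and every crossing parameter $0<\lambda<\pi$, the eigenvalue of least real part in each charge sector is real, simple and given by real Bethe roots. We determine its $1/N$ correction, which yields the central charge $n-1$ and the Coulomb gas weights. For $n=3$, we also treat the loop and RSOS models. This proves the predicted free energy, central charge and watermelon dimensions of the fully packed loop model on honeycomb cylinders, for loop fugacities $0\le\beta<2$, and the effective central charge $2-24/(pp')$ of the $A_2^{(1)}$ RSOS chains, including the non-unitary ones. No assumption is made on the location of Bethe roots or of zeros of eigenvalues.
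\end{abstract}

\noindent\textbf{Keywords:} Vertex models, loop models, RSOS models, finite-size corrections, canonical bases

\tableofcontents

\section{Introduction}

Solvable lattice models~\cite{BaxterBook} give direct access to the conformal field theories that describe two-dimensional critical points. On a cylinder of circumference $N$, the central charge and the conformal weights are read from the terms of order $1/N$ in the leading eigenvalues~\cite{BCN,Affleck}. Two tasks are involved: to find which solution of the Bethe or functional equations gives the leading eigenvalue, and to expand that solution for large $N$.

For the $A_{n-1}^{(1)}$ models, the expected answers have long been known. The vertex models were solved by the nested Bethe ansatz in~\cite{BdVV}, and their finite-size corrections were computed in~\cite{dV,AM,ZJ}. The $A_2^{(1)}$ loop model contains the fully packed loop model on the honeycomb lattice~\cite{Resh}, whose free energy and exponents were obtained in~\cite{Baxter70,BSY,KGN}. The RSOS models were introduced in~\cite{JMO} and related to non-unitary minimal models in~\cite{Nakanishi}. Morin-Duchesne, Pearce and Rasmussen~\cite{MDPR} derived closed $Y$-systems for the $A_2^{(1)}$ models and proposed extracting the conformal data from them. For the groundstate, this was done in~\cite{MDKP} along two series of roots of unity. In these Bethe ansatz and $Y$-system calculations, the pattern of roots or zeros of the groundstate is assumed, or inferred from small systems.

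Rigorous work has concentrated on the six-vertex model, $n=2$. Its groundstate was identified by Yang and Yang~\cite{YY}. Kozlowski~\cite{Koz} proved condensation of the roots and, in the critical regime, finite-size expansions at non-zero magnetisation. The estimates of~\cite{DKKMT} reach zero magnetisation but do not resolve the central charge. Recent results on the height function can be found in~\cite{DKLM,ADHLM}. For $n\ge3$ there is a further obstacle. The Hamiltonian has non-real eigenvalues and the vertex weights are complex, so neither the variational principle nor the Perron--Frobenius theorem applies in the spin basis.

In this paper, we carry out both tasks for every $n$ and every $0<\lambda<\pi$. We prove that the eigenvalue of least real part of the Hamiltonian, in a sector of fixed $s\ell(n)$ charge $\mb$, is
\begin{equation}
E_0=Ne_\infty+\frac{2\pi v_F}{N}\Big(\frac{\pi-\lambda}{4\pi}\,\|\mb\|^2-\frac{n-1}{12}\Big)+O(N^{-1-\delta}),
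\end{equation}
with explicit $e_\infty$ and $v_F$, and $\delta>0$. We prove the corresponding expansions for the Hamiltonian and transfer matrix of the $A_2^{(1)}$ loop model, and for the $A_2^{(1)}$ RSOS Hamiltonians. Positivity is recovered by a change of basis. In a canonical basis for $U_q(\widehat{s\ell}(N))$, where $N$ is the \emph{length} of the chain, the off-diagonal entries of minus the Hamiltonian are non-negative integers that do not depend on $\lambda$. The groundstate therefore never meets another level, and we can follow it from the ferromagnetic point $\lambda=\pi$.

Section~\ref{sec:models} defines the models. Section~\ref{sec:tools} states three propositions on the groundstate, and Section~\ref{sec:results} gives the main theorems. Section~\ref{sec:conclusion} describes what remains open. The longer proofs are collected in Appendices~\ref{app:pos}--\ref{app:RSOS}.

\section{$A_{n-1}^{(1)}$ models and Hecke algebras}\label{sec:models}

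Throughout, $N\ge3$, $0<\lambda<\pi$ and
\begin{equation}
q=\eE^{\ir\lambda},\qquad \beta=2\cos\lambda,\qquad g=1-\frac\lambda\pi,\qquad h=\frac\pi n,\qquad \epsilon=\frac{n\lambda}\pi,\qquad v_F=\frac{2\sin\lambda}{\epsilon}.
\end{equation}
For a vector in $\mathbb R^n$, $\|\cdot\|$ is the Euclidean norm of its projection orthogonal to $(1,\dots,1)$. The simple roots of $s\ell(n)$ are $\alpha_1,\dots,\alpha_{n-1}$. Positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $n$ and $\lambda$, and on $u$ in statements about transfer matrices. Asymptotic statements are for $N$ large enough.

\subsection{The vertex models}

Define $U$ on $\mathbb C^n\otimes\mathbb C^n$ by
\begin{equation}\label{eq:U}
U|aa\rangle=0,\qquad U|ab\rangle=q^{\operatorname{sgn}(b-a)}|ab\rangle+|ba\rangle\quad(a\ne b).
\end{equation}
With $P$ the permutation and $\phib\in\mathbb R^n$ a vector of twist angles, the transfer matrix is
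\begin{equation}
\Tb(u)=\operatorname{tr}_0\big[\operatorname{diag}(\eE^{\ir\phi_a})_0\,R_{0N}(u)\cdots R_{01}(u)\big],\qquad R(u)=P\,\frac{\sin(\lambda-u)+U\sin u}{\sin\lambda}.
\end{equation}
The operator $\Omega=\Tb(0)$ moves the last letter $a$ of a word to the front and multiplies by $\eE^{\ir\phi_a}$. Let $U_j$ act on the sites $j,j+1$, and set $U_N=\Omega U_{N-1}\Omega^{-1}$. The Hamiltonian is
\begin{equation}\label{eq:H}
\Hb=-\sum_{j=1}^NU_j=-\sin\lambda\;\Tb(0)^{-1}\Tb'(0)-N\cos\lambda.
\end{equation}
The sector $\mathsf V(\mb,\phib)$ is spanned by the words with $m_a$ letters equal to $a$. In any sector of any of our models, $E_0$ denotes the least real part of an eigenvalue of $\Hb$.

The operators $G_j=q-U_j$ and $\Omega^{\pm1}$ represent the extended affine Hecke algebra, whose commuting Bernstein generators are
\begin{equation}
L_j=G_{j-1}^{-1}\cdots G_1^{-1}\,\Omega\,G_{N-1}\cdots G_j.
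\end{equation}
We have $G|aa\rangle=q|aa\rangle$, and $G|ab\rangle=-|ba\rangle$ for $a<b$. Hence the weakly increasing word generates its sector and is an eigenvector of each $L_j$. If position $j$ carries the $i$-th letter equal to $a$, the eigenvalue is
\begin{equation}\label{eq:segments}
\eE^{\ir\phi_a}(-1)^{N-m_a}q^{m_a+1-2i},\qquad 1\le i\le m_a.
\end{equation}
Comparing dimensions, $\mathsf V(\mb,\phib)$ is the module induced from the $n$ segments \eqref{eq:segments}.

\subsection{The $A_2^{(1)}$ loop model}\label{sec:loop}

We use the conventions of~\cite{MDPR}. A link state has $N$ nodes on the boundary of a half-infinite cylinder. Of these, $v$ are vacant, $d$ are joined to infinity by defects, and the others are paired by arcs, all without crossings. These states span the standard module $\stan_{N,d,v}$. Contractible loops have weight $\beta$, non-contractible loops have weight $\alpha=2\cos\phi$, a defect that crosses the seam acquires a phase $\eE^{\pm\ir\phi}$, and joining two defects gives zero.

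On two adjacent nodes, let $\mathsf n_k$ project on the states where $k$ of them are occupied. Let $\mathsf p$ exchange an occupied node with a vacant one, and let $e$ be the Temperley--Lieb generator on two occupied nodes; both vanish on the other states. The transfer matrix $\Tb(u)$ is a periodic row of the face operators
\begin{equation}\label{eq:face}
\frac{\sin(\lambda-u)}{\sin\lambda}(\mathsf n_0+\mathsf n_2)+\mathsf n_1+\frac{\sin u}{\sin\lambda}(e+\mathsf p),
\end{equation}
and the Hamiltonian is $\Hb=-\sum_j(e+\mathsf p+\cos\lambda\,\mathsf n_1)_{j,j+1}$.

These operators have the same joint spectrum, with multiplicities, as in the vertex sector
\begin{equation}\label{eq:dict}
n=3,\qquad\mb=\big(\tfrac{N-v+d}2,\tfrac{N-v-d}2,v\big),\qquad\phib=(\phi,-\phi,0).
\end{equation}
To see this, send vacancies to $|3\rangle$, defects to $|1\rangle$ and arcs to $q^{1/2}|12\rangle+q^{-1/2}|21\rangle$, with the seam phases of~\cite[Section 2.4]{MDPR}. The leading terms as $q\to\infty$ put link states in bijection with words, so the map is invertible for generic $q$, which suffices for characteristic polynomials. The resulting vertex weights differ from ours by factors $\eE^{\pm\ir u}$ where the horizontal line changes to or from the colour $3$. These factors cancel along a periodic row.

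The same cancellation shows that a cyclic relabelling of the colours preserves the spectrum. For real $u$, reversing the order of the colours and the sign of $\phib$ conjugates it. The loop matrices are real when $d=0$ or $\phi=0$. In these cases we may therefore reorder the colours in \eqref{eq:dict} arbitrarily, up to a change of sign of $\phib$.

\subsection{The $A_2^{(1)}$ RSOS models}

Let $3\le p<p'$ be coprime, with $p'\ge5$, and take $\lambda=\pi(p'-p)/p'$, so that $g=p/p'$. A height is a vector $\nu\in\mathbb Z^3$, modulo $(1,1,1)$, with $\nu_1\ge\nu_2\ge\nu_3\ge\nu_1-p'+3$. A step of type $a$ increases $\nu_a$ by one. The state space is spanned by the closed paths of length $N\in3\mathbb N$. On two consecutive steps starting from $\nu$, the non-zero entries of $U$ are~\cite{JMO,MDPR}
\begin{equation}\label{eq:URSOS}
\langle ab|U|ab\rangle=\langle ab|U|ba\rangle=\frac{\sin\lambda(\nu_{ab}+1)}{\sin\lambda\nu_{ab}},\qquad\nu_{ab}=\nu_a-\nu_b+b-a,\qquad a\ne b,
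\end{equation}
with forbidden paths omitted. Again $\Hb=-\sum_{j=1}^NU_j$.

\section{Positivity and the groundstate}\label{sec:tools}

\subsection{Positive bases}

We call a matrix \emph{essentially positive} if it is real and irreducible, with non-negative off-diagonal entries. By the Perron--Frobenius theorem, such a matrix has a real, algebraically simple eigenvalue with a positive eigenvector, and every other eigenvalue has a smaller real part.

\begin{Proposition}\label{prop:PF}
(i) On $\mathsf V(\mb,0)$, the operator $-\Hb$ has the characteristic polynomial of an essentially positive matrix $\beta D+A$. Here $D$ is diagonal, and $D$ and $A$ are non-negative integer matrices that depend neither on $\lambda$ nor on the order of the $m_a$.

(ii) On $\stan_{N,d,v}$, the matrix of $-\Hb$ is essentially positive if $\phi=0$, or if $d=0$ and $\alpha>0$.
\end{Proposition}

The proof is in Appendix~\ref{app:pos}. As an example, for $\mb=(1,1,1)$ the eigenvalues of $-\Hb$ are $3\cos\lambda\pm\sqrt{8+\cos^2\lambda}$ and, twice each, $3\cos\lambda\pm\ir\sin\lambda$. With $\Pi$ the cyclic $3\times3$ permutation matrix, these are the eigenvalues of
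\begin{equation}
\begin{pmatrix}\beta I&I\\2I+3\Pi+3\Pi^{-1}&2\beta I\end{pmatrix}.
\end{equation}

\subsection{Real Bethe roots}

Let $m_1\ge\dots\ge m_n$ and $M_a=m_{a+1}+\dots+m_n$, so that $M_0=N$ and $M_n=0$. We use the variable $x=2\ir u/\epsilon$ and write
\begin{equation}
Q_a(x)=\prod_{j=1}^{M_a}\sinh\tfrac\epsilon2(x-x^a_j),\qquad x^0_j=0.
\end{equation}
The eigenvalues produced by the nested Bethe ansatz~\cite{BdVV} are $T(u)=\sum_{a=1}^n\Lambda_a(x)$, where
\begin{equation}\label{eq:Lambda}
\Lambda_a(x)=(-1)^{m_a}\eE^{\ir\phi_a}\Big(\frac{\sin u}{\sin\lambda}\Big)^{N}\frac{Q_{a-1}(x-\ir(a+1)h)\,Q_a(x-\ir(a-2)h)}{Q_{a-1}(x-\ir(a-1)h)\,Q_a(x-\ir ah)}.
\end{equation}
For $b=1,2$, let $\theta_b(y)=\frac1\pi\arctan\big(\cot\frac{b\lambda}2\tanh\frac{\epsilon y}2\big)$. For $1\le a\le n-1$, the counting functions
\begin{equation}\label{eq:Z}
Z_a(y)=\frac{M_a}2+\frac{\phi_a-\phi_{a+1}}{2\pi}+\sum_{b=a\pm1}\sum_j\theta_1(y-x_j^b)-\sum_j\theta_2(y-x_j^a)
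\end{equation}
satisfy
\begin{equation}\label{eq:ratio}
\Lambda_a(x)/\Lambda_{a+1}(x)=\eE^{2\pi\ir Z_a(x-\ir ah)}.
\end{equation}
By a \emph{real solution} we mean real numbers $x^a_1<\dots<x^a_{M_a}$ such that
\begin{equation}\label{eq:BAE}
Z_a(x^a_j)=j-\tfrac12,\qquad 1\le a\le n-1,\quad1\le j\le M_a.
\end{equation}
The poles of $T(u)$ then cancel. Only $\Lambda_1$ contributes to \eqref{eq:H}, which gives the energy
\begin{equation}\label{eq:E}
E=-2\pi v_F\sum_j\theta_1'(x^1_j)=-\sum_j\frac{2\sin^2\lambda}{\cosh\epsilon x^1_j-\cos\lambda}.
\end{equation}

\begin{Proposition}\label{prop:Bethe}
Consider $\mathsf V(\mb,0)$, or $\stan_{N,d,v}$ with $\phi=0$, or $\stan_{N,0,v}$ with $0<\phi<\min(\frac\pi2,\pi-\lambda)$. Order the colours so that $m_1\ge\dots\ge m_n$. There is a real solution with $E=E_0$, and $T(u)$ is the eigenvalue of $\Tb(u)$ on the groundstate.
\end{Proposition}

The proof is in Appendix~\ref{app:Bethe}.

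\subsection{Counting functions}

For a real solution, set
\begin{equation}
\Ns_a(y)=\#\{j:x_j^a\le y\},\qquad B_a=Z_a-\Ns_a,\qquad\sigma_a(y)=\frac{\sin ah}{2\pi(\cosh y-\cos ah)}.
\end{equation}
At each root, $B_a$ jumps from $\frac12$ to $-\frac12$. We also use the notation
\begin{equation}
\Delta^\pm=\frac1{2g}\Big\|\frac{\phib}{2\pi}\pm\frac g2\mb\Big\|^2,\qquad K=1+\|\mb\|,\qquad\varrho=\frac{K^2}N\Big(\frac KN\Big)^{\delta},
\end{equation}
\begin{equation}
e_\infty=-2\sin\lambda\int_{-\infty}^\infty\frac{\sinh(\pi-\lambda)t\,\sinh(n-1)\lambda t}{\sinh\pi t\,\sinh n\lambda t}\,dt.
\end{equation}

\begin{Proposition}\label{prop:count}
There are $\delta\in(0,\frac12]$ and $\eta_0>0$ such that every real solution with $|\phi_a|\le\pi$ satisfies
\begin{equation}\label{eq:ES}
E=Ne_\infty+2\pi v_F\,S,\qquad S=\sum_a\int\sigma_a\,dB_a,
\end{equation}
and has the following properties.
\begin{enumerate}
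\item[(a)] $B_a(y)-B_a(y')\le C$ whenever $y<y'$.
\item[(b)] If $K\le\eta_0N$, then $S=\frac1N\big(\Delta^++\Delta^--\frac{n-1}{12}\big)+O(\varrho)$.
\item[(c)] For each $\eta>0$, there is $c_\eta>0$ such that $S\ge c_\eta N$ if $K\ge\eta N$ and $N$ is large enough.
\end{enumerate}
\end{Proposition}

The proof is in Appendix~\ref{app:count}. The estimates apply to every real solution, so uniqueness is not needed.

\section{Finite-size corrections and conformal data}\label{sec:results}

\subsection{The vertex models}

\begin{Theorem}\label{thm:vertex}
Let $n\ge2$ and $0<\lambda<\pi$. In each sector $\mathsf V(\mb,0)$, there is a unique eigenvalue of $\Hb$ of least real part, and it is real and simple. Uniformly in $\mb$,
\begin{equation}\label{eq:main}
E_0=Ne_\infty+\frac{2\pi v_F}N\Big(\frac g4\|\mb\|^2-\frac{n-1}{12}\Big)+O(\varrho),\qquad E_0\ge Ne_\infty+\frac{cK^2-C}N.
\end{equation}
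In particular, for large $N$ divisible by $n$, the groundstate of the whole chain is unique and has energy
\begin{equation}
Ne_\infty-\frac{\pi v_F(n-1)}{6N}+O(N^{-1-\delta}).
\end{equation}
\end{Theorem}

\begin{proof}
The first claim is Proposition~\ref{prop:PF}(i), which also allows us to order the $m_a$. For $K\le\eta_0N$, the expansion follows from Propositions~\ref{prop:Bethe} and~\ref{prop:count}(b). For larger $K$ it only states that $E_0=O(N)$. The lower bound follows from the expansion if $K\le\eta N$ with $\eta$ small, and from Proposition~\ref{prop:count}(c) otherwise. It confines the overall minimum to bounded $K$, where the expansion selects $\|\mb\|=0$.
\end{proof}

\subsection{The loop model}

For $0<\lambda\le\frac\pi2$, define
\begin{multline}\label{eq:kappa}
\log\kappa(u)=\int_{-\infty}^\infty\frac{dt}{t\sinh\pi t}\bigg[\frac{\cosh(\pi-2\lambda)t\,\sinh ut\,\sinh(\lambda-u)t}{\cosh\lambda t}\\
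+\frac{\sinh2ut\,\sinh(\pi-\lambda)t\,\sinh^2\lambda t}{\sinh2\lambda t\,\sinh3\lambda t}\bigg].
\end{multline}
The integral is holomorphic for $0\le\Re u<2\lambda$, and $\kappa(u)\ge1$ for $0\le u\le\lambda$.

\begin{Theorem}\label{thm:loop}
On $\stan_{N,d,v}$, take $\phi=0$ if $d>0$, and $0\le\phi\le\min(\frac\pi2,\pi-\lambda)$ if $d=0$. Put
\begin{equation}
X=\frac{\phi^2}{2\pi^2g}+\frac g8d^2+\frac g{24}(N-3v)^2.
\end{equation}
(i) For $0<\lambda<\pi$, the estimates \eqref{eq:main} hold with $n=3$ and with $X$ in place of $\frac g4\|\mb\|^2$.

\noindent(ii) Let $0<u\le\lambda\le\frac\pi2$, and let $T_0(u)$ be the spectral radius of $\Tb(u)$. For some $\eta_1>0$ and all $K\le\eta_1N$,
\begin{equation}\label{eq:Tmain}
\log T_0(u)=N\log\kappa(u)-\frac{2\pi}N\sin\Big(\frac{2\pi u}{3\lambda}\Big)\Big(X-\frac16\Big)+O(\varrho).
\end{equation}
In every standard module, $\log T_0(u)\le N\log\kappa(u)-(cK^2-C)/N$.
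\end{Theorem}

By \eqref{eq:dict}, $X=\Delta^++\Delta^-$. For $\phi<\min(\frac\pi2,\pi-\lambda)$, part (i) is therefore proved exactly as Theorem~\ref{thm:vertex}, and part (ii) is proved in Appendix~\ref{app:T}. The estimates are uniform in $\phi$, and $E_0$ and $T_0$ are continuous in $\phi$, so the endpoint is included.

For $d=0$ and $v=N/3$, the effective central charge is
\begin{equation}
2-12X=2-\frac{6\phi^2}{\pi(\pi-\lambda)}.
\end{equation}
This is the value that was obtained in~\cite{MDKP} for $\lambda=\pi/p'$ and $\lambda=\pi-\pi/p'$ under analyticity assumptions.

\subsection{Fully packed loops}

At $u=\lambda$, the five surviving tiles in \eqref{eq:face} have weight one. Each face then represents two vertices of a honeycomb lattice, and every vertex is visited~\cite{Resh}. Take $\alpha=\beta\in[0,2)$ and $N\in3\mathbb N$. By Theorem~\ref{thm:loop}, the largest eigenvalue over all standard modules satisfies
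\begin{equation}
\log T_{\max}=N\int_{-\infty}^\infty\frac{\sinh^2\lambda t\,\sinh(\pi-\lambda)t}{t\,\sinh\pi t\,\sinh3\lambda t}\,dt+\frac{\sqrt3}2\,\frac{\pi}{6N}\Big(2-\frac{6(1-g)^2}g\Big)+O(N^{-1-\delta}).
\end{equation}
With $d\ge1$ defects, the best choice of $v$ is $N/3$ for even $d$ and $N/3\pm1$ for odd $d$. The gap in $\log T_0$ is then $\sqrt3\,\pi X_d/N+O(N^{-1-\delta})$, with
\begin{equation}
X_{2k}=\frac g2k^2-\frac{(1-g)^2}{2g},\qquad X_{2k-1}=\frac g2(k^2-k+1)-\frac{(1-g)^2}{2g}.
\end{equation}
These are the free energy of~\cite{Baxter70} and the central charge and watermelon dimensions of~\cite{BSY,KGN}. The case $\beta=0$ describes Hamiltonian walks. There the integral equals $\log(3\sqrt3/4)$~\cite{BSY}, which gives the growth rate $3^{3/4}/2$ per vertex on wide cylinders. The central charge is $-1$, and $X_1=X_2=0$.

\subsection{The RSOS models}

\begin{Theorem}\label{thm:RSOS}
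For the periodic $A_2^{(1)}$ RSOS chain with parameters $(p,p')$,
\begin{equation}
E_0=Ne_\infty-\frac{\pi v_F}{6N}\Big(2-\frac{24}{pp'}\Big)+O(N^{-1-\delta}).
\end{equation}
\end{Theorem}

The bracket is the effective central charge of the minimal model $W_3(p,p')$. The proof is in Appendix~\ref{app:RSOS}.

\section{Conclusion}\label{sec:conclusion}

We have identified the groundstate of every charge sector of the critical $A_{n-1}^{(1)}$ chains and determined its conformal correction. For $n=3$, this gives central charges for all three kinds of model studied in~\cite{MDPR}.

The conformal data established here are finite-size amplitudes of leading eigenvalues. We have not proved convergence of correlation functions, nor classified the excited states within a sector, which would be needed for the characters. For the transfer matrix, dominance is proved only for the loop model with non-negative weights. The rational point $\lambda=0$ is excluded because the constant in Proposition~\ref{prop:count}(a) diverges there.

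For a twisted chain, the dimensions that enter the matrix $A$ in Appendix~\ref{app:pos} are replaced by characters. Finding the twists for which its entries remain non-negative is a possible route to Theorem~\ref{thm:RSOS} in higher rank.

\appendix

\section{Proof of positivity}\label{app:pos}

\subsection{Canonical bases}

The matrices constructed here are finite versions of Lusztig's periodic $W$-graphs~\cite{Lusztig}; see also~\cite{VV,KP}. We obtain them through skew Howe duality~\cite{CKM}.

Let $q$ be an indeterminate, and let $E_j,F_j,K_j$, $j\in\mathbb Z_N$, generate $U_q'(\widehat{s\ell}(N))$. The fundamental module $W_m$ has a basis labelled by the $m$-element subsets of $\mathbb Z_N$. The generator $F_j$ replaces $j$ by $j+1$ when possible, and $E_j$ does the reverse. Set $W=W_{m_1}\otimes\dots\otimes W_{m_n}$, with the coproduct
\begin{equation}
E_j\mapsto E_j\otimes K_j^{-1}+1\otimes E_j,\qquad F_j\mapsto F_j\otimes1+K_j\otimes F_j.
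\end{equation}
In the zero weight space of $W$, each site lies in exactly one of the $n$ subsets, so this space is $\mathsf V(\mb,0)$. Suppose that the sites $j,j+1$ have colours $a<b$. Then $E_jF_j$ sends $|ab\rangle$ to $q|ab\rangle+|ba\rangle$, and $|ba\rangle$ to $|ab\rangle+q^{-1}|ba\rangle$. It annihilates $|aa\rangle$. Thus
\begin{equation}
U_j=E_jF_j,\qquad j=1,\dots,N.
\end{equation}

We omit any trivial factors of $W$. Let $\mathcal M$ be the extremal weight module whose weight is the sum of the level-zero fundamental weights $\varpi_{m_a}$. Let $\mathcal G=\prod_mGL(\#\{a:m_a=m\})$. We use three published results.
\begin{enumerate}
\item The module $W$ is simple over $\mathbb Q(q)$~\cite{AK,Kash02}.
\item The module $\mathcal M$ embeds in $W[z_1^{\pm1},\dots,z_n^{\pm1}]$, with its generator sent to the product of the extremal vectors. It is stable under multiplication by the characters of $\mathcal G$, written as Laurent polynomials in the $z_a$. Its global basis consists of the products $s\,b$, where $s$ runs over the irreducible characters of $\mathcal G$ and $b$ over a set $\mathcal B$ with $\dim W$ elements~\cite[Section 4]{BN}.
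\item The matrix entries of $E_j$ and $F_j$ in this basis lie in $\mathbb N[q,q^{-1}]$. Indeed, the canonical basis of modified quantum affine $s\ell(N)$ has structure constants in $\mathbb N[q,q^{-1}]$~\cite{FS}, and its non-zero images in $\mathcal M$ form the global basis~\cite{Kash94}.
\end{enumerate}

Let $b$ be a global basis vector of classical weight zero, and let $\mathcal L$ be the crystal lattice. Twice a simple root is not a weight of $W$, so $b$ has components only in spins $0$ and $1$ of the $j$-th copy of $U_q(s\ell(2))$. In particular, the crystal statistic $\varepsilon_j(b)$ is $0$ or $1$.

If $\varepsilon_j(b)=1$, then $b\in F_j\mathcal M$, and $E_jF_jb=(q+q^{-1})b$. If $\varepsilon_j(b)=0$, then $b=b_0+F_jb_1$ with $E_jb_0=E_jb_1=0$ and $F_jb_1\in q\mathcal L$. Therefore
\begin{equation}
E_jF_jb=(q+q^{-1})F_jb_1\in\mathcal L.
\end{equation}
The coefficients of this vector are Laurent polynomials that are regular at $q=0$ and invariant under $q\to q^{-1}$. They are thus integers, and they are non-negative by 3.

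Now set every $z_a=1$. By 1, this maps $\mathcal M$ onto $W$. It replaces each character $s$ by its dimension, so by 2 the image of $\mathcal B$ is a basis of $W$. In the zero weight part of this basis,
\begin{equation}\label{eq:Wgraph}
U_j=(q+q^{-1})D_j+A_j,
\end{equation}
where $D_j$ is diagonal with entries $0$ and $1$, and $A_j$ is a non-negative integer matrix. These matrices depend only on $\mathcal M$, and not on the order of the $m_a$. Put $D=\sum_jD_j$ and $A=\sum_jA_j$. The characteristic polynomials of $-\Hb$ and $(q+q^{-1})D+A$ are equal as Laurent polynomials in $q$, and hence at $q=\eE^{\ir\lambda}$.

\subsection{Irreducibility}

Suppose that $A$ is reducible. Since the $A_j$ are non-negative, the matrices \eqref{eq:Wgraph} have a common proper invariant subspace. Specialise $q$ to a prime number at which the change of basis is regular and invertible. In the basis of words, the $U_j$ are now real symmetric, so $\mathsf V(\mb,0)$ is the direct sum of two proper subspaces invariant under all the $U_j$.

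At this value of $q$, the matrix $\sum_jU_j$ is essentially positive in the basis of words. Its leading eigenvector $\psi$ is thus fixed by $\Omega$ and lies in one of the two subspaces. Conjugation by $\Omega$ permutes the $U_j$, so $\psi$ generates a proper submodule for the extended affine Hecke algebra.

On the other hand, a module induced from segments is irreducible unless two of them are linked, meaning that their union is a segment and neither contains the other~\cite{Zel,Rog}. For $\phib=0$, two of the segments \eqref{eq:segments} are nested if their lengths have the same parity, and lie in different cosets of $q^{2\mathbb Z}$ otherwise. They are never linked. This contradiction proves Proposition~\ref{prop:PF}(i).

For part (ii), the diagonal entries are real and the off-diagonal entries are sums of terms $1$ and $\alpha$. Encode a link state by a word, with $1$ for a defect or the opening of an arc, $2$ for the closing of an arc, and $3$ for a vacancy. The generator $e$ turns any cyclically adjacent pair $21$ into $12$, with weight $1$ or $\alpha$, and $\mathsf p$ moves a letter $3$ in either direction. These moves lead from any word to any other with the same letters. \qed

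\section{Identification of the groundstate}\label{app:Bethe}

We prove Proposition~\ref{prop:Bethe}. The use of convexity and continuity follows~\cite{YY}, and the last step is an algebraic form of the continuation argument of~\cite{Dancer}. All twists below satisfy
\begin{equation}\label{eq:adm}
\max_{a,b}|\phi_a-\phi_b|<2\pi g.
\end{equation}

\paragraph{Step 1: compactness.}
Let $F^a_j=Z_a(x_j^a)-j+\frac12$. Suppose that a non-empty set $\mathcal A$, containing $k_a$ roots of type $a$, moves infinitely far to the right of the origin and of all other roots. In $\sum_{\mathcal A}F^a_j$, the terms internal to $\mathcal A$ cancel because the $\theta_b$ are odd. We have $\theta_1(\infty)=g/2$ and $\theta_2(\infty)=g-\frac12$, and the sum of $k_a$ distinct numbers $j-\frac12$ is at most $k_a(M_a-k_a/2)$. With $\gamma=\sum_ak_a\alpha_a$, this gives
\begin{equation}\label{eq:escape}
\lim\sum_{\mathcal A}F^a_j\ge\frac{(\gamma,\phib)}{2\pi}+\frac g2(\gamma,\mb)+\frac g2\|\gamma\|^2>0.
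\end{equation}
For the last inequality, $(\gamma,\mb)\ge0$ by the ordering of the $m_a$. Also, $\gamma$ is an integer vector with zero sum, so $|(\gamma,\phib)|\le\frac12\|\gamma\|^2\max|\phi_a-\phi_b|$. For a set that moves to the left, the limit is negative in the same way.

Hence the roots of a real solution stay bounded when $(\lambda,\phib)$ stays in a compact set satisfying \eqref{eq:adm}. Roots of the same type also stay apart, since $|Z_a'|\le CN$ on such a set and $Z_a$ increases by one between consecutive roots. The real solutions over this set of parameters therefore form a compact set.

\paragraph{Step 2: existence for $\lambda\ge\pi/2$.}
The $F^a_j$ are the partial derivatives of a function of the roots. Its Hessian is the quadratic form
\begin{equation}
\sum_{a,j,l}\theta_1'(x^a_j-x^{a-1}_l)(\xi^a_j-\xi^{a-1}_l)^2-\sum_a\sum_{j<l}\theta_2'(x^a_j-x^a_l)(\xi^a_j-\xi^a_l)^2,\qquad\xi^0_l=0.
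\end{equation}
This is positive definite, because $\theta_1'>0\ge\theta_2'$. The slope of the function at infinity in a direction $\xi\ne0$ is the limit of
\begin{equation}
\sum\xi^a_jF^a_j=\int_0^\infty\Big(\sum_{\xi^a_j>t}F^a_j-\sum_{\xi^a_j<-t}F^a_j\Big)dt,
\end{equation}
which is positive by Step 1. There is thus a unique critical point, and it is analytic in $(\lambda,\phib)$. Its roots are ordered because the $Z_a$ are increasing.

The norm formula of~\cite{TV,HLPRS} states that the pairing of a Bethe vector with its dual is the Jacobian of the logarithmic Bethe equations, times a product of elementary factors. These factors are finite and non-zero if no two of the points $x^a_j+\ir ah$, of which at least one has $a\ge1$, differ by $0$ or $\pm2\ir h$ modulo $2\pi\ir/\epsilon$, their types being equal or adjacent. For a real solution, this holds whenever $\lambda\ne2\pi/3$. The Bethe vector is then non-zero, so
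\begin{equation}\label{eq:joint}
\det\big[z(\Hb-E)+z'(\Tb(u)-T(u))\big]=0\qquad\text{for all }z,z',u.
\end{equation}
By continuity, this also holds at $\lambda=2\pi/3$.

\paragraph{Step 3: identification for $\lambda\ge\pi/2$.}
At $\lambda=\pi$ and $\phib=0$, \eqref{eq:U} gives $\Hb=\sum_j(1-P_{j,j+1})$. In each sector, its lowest eigenvalue is $0$ and is simple. By \eqref{eq:E}, $E\to0$ as $\lambda\to\pi$, so $E=E_0$ for $\lambda$ near $\pi$.

By Proposition~\ref{prop:PF}, $E_0$ is a simple eigenvalue for all the parameters considered. On a connected family of real solutions satisfying \eqref{eq:joint}, the condition $E=E_0$ is therefore both open and closed. It follows that $E=E_0$ for all $\lambda\ge\pi/2$, first for $\phi=0$ and then, in the loop model with $d=0$, for $0\le\phi<\pi-\lambda$.

\paragraph{Step 4: continuation to $\lambda<\pi/2$.}
Fix the twist. Since $\phi<\pi/2$, there is $\lambda_1>\pi/2$ such that \eqref{eq:adm} holds for $0<\lambda<\lambda_1$. The equations $\exp(2\pi\ir F^a_j)=1$ are rational in the real coordinates $\cot\frac\lambda2$ and $\exp(\epsilon x^a_j)$. The solutions of Step 2 with $\pi/2<\lambda<\lambda_1$ are non-degenerate and form an analytic arc. Its Zariski closure is thus an irreducible real algebraic curve $\Gamma$.

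The real points of the normalisation of $\Gamma$ form a one-dimensional analytic manifold without boundary. Those that lie over real solutions with $0<\lambda<\lambda_1$ form an open subset, because the $F^a_j$ are continuous and integer-valued near them. Let $\Gamma_0$ be the component of this subset that contains the arc.

By Step 1, the map $\lambda:\Gamma_0\to(0,\lambda_1)$ is proper. It takes values arbitrarily close to $\lambda_1$, so $\Gamma_0$ is an open interval, and $\lambda$ tends to $0$ or $\lambda_1$ at each end. By uniqueness in Step 2, all but finitely many $\lambda>\pi/2$ have a single preimage. Only one end can therefore tend to $\lambda_1$, and $\Gamma_0$ covers $(0,\lambda_1)$.

The identity \eqref{eq:joint} holds on $\Gamma_0$ by analyticity, and $E=E_0$ on $\Gamma_0$ as in Step 3. Finally, \eqref{eq:joint} says that $(E,T(u))$ is a joint eigenvalue of two commuting operators. As $E_0$ is simple, $T(u)$ is the eigenvalue of $\Tb(u)$ on the groundstate. \qed

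\section{Estimates for the counting functions}\label{app:count}

We prove Proposition~\ref{prop:count}. The argument for (a) is related to the condensation estimate of~\cite{DKKMT}. The use of antisymmetry in (b) is the device of~\cite{KBP,DdV}, applied here at finite $N$.

\subsection{Linear relations}

With the convention $\hat f(t)=\int\eE^{\ir\epsilon ty}f(y)\,dy$, we have
\begin{equation}
\widehat{\theta_b'}=\frac{\sinh(\pi-b\lambda)t}{\sinh\pi t},\qquad1+\widehat{\theta_2'}=2\cosh\lambda t\;\widehat{\theta_1'},\qquad\hat\sigma_a=\frac{\sinh(n-a)\lambda t}{\sinh n\lambda t}.
\end{equation}
Differentiating \eqref{eq:Z} gives $Z_a'=\theta_1'*(d\Ns_{a-1}+d\Ns_{a+1})-\theta_2'*d\Ns_a$, where $d\Ns_0$ is a mass $N$ at the origin and $d\Ns_n=0$. Substituting $\Ns_a=Z_a-B_a$ in the last term, we find
\begin{equation}\label{eq:rankone}
Z_a'=s*(d\Ns_{a-1}+d\Ns_{a+1})+r*dB_a,\qquad\hat s=\frac1{2\cosh\lambda t},\qquad\hat r=\hat s\,\frac{\sinh(\pi-2\lambda)t}{\sinh(\pi-\lambda)t}.
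\end{equation}
Here $s(y)=1/(4h\cosh\frac{\pi y}{2h})$. For $\lambda\le\pi/2$, $r$ is the convolution of $s$ with a non-negative function.

Let $\mathsf C(t)$ be the tridiagonal matrix of size $n-1$ with diagonal entries $2\cosh\lambda t$ and neighbouring entries $-1$. Its inverse is symmetric, with
\begin{equation}
(\mathsf C^{-1})_{ab}=\frac{\sinh a\lambda t\,\sinh(n-b)\lambda t}{\sinh\lambda t\,\sinh n\lambda t}\quad(a\le b).
\end{equation}
Solving for all the $d\Ns_a$ at once gives, in vector notation,
\begin{gather}
Z'=N\sigma+\mathsf R'*B,\qquad\hat{\mathsf R}=1-\mathsf C^{-1}/\,\widehat{\theta_1'},\label{eq:full}\\
\theta_1'*d\Ns_1=N\theta_1'*\sigma_1-\sum_a\sigma_a*dB_a.\label{eq:first}
\end{gather}
Evaluating \eqref{eq:first} at $0$ proves \eqref{eq:ES}.

The matrix $\hat{\mathsf R}$ is even and symmetric. In a strip around the real axis, it is holomorphic and decays exponentially. We fix $\delta\in(0,\frac12]$ such that $\mathsf R$ and each of its derivatives are $O(\eE^{-\delta|y|})$. Since $\mathsf C(0)$ is the Cartan matrix, \eqref{eq:Z} gives
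\begin{equation}\label{eq:ends}
B_a(\pm\infty)=\Big(\alpha_a,\frac{\phib}{2\pi}\pm\frac g2\mb\Big),\qquad\tfrac12B(\pm\infty)\cdot\big(1-\hat{\mathsf R}(0)\big)B(\pm\infty)=\Delta^\pm.
\end{equation}

\subsection{Proof of (a)}

Let $\mathcal D=\sup_{y<y'}(B_a(y)-B_a(y'))$, which is finite. If $\lambda\ge\pi/2$, then $Z_a$ is non-decreasing, and we put $\mu=0$. If $\lambda<\pi/2$, then $Z_a-r*B_a$ is non-decreasing by \eqref{eq:rankone}, and we put $\mu=\hat r(0)=\frac{\pi-2\lambda}{2(\pi-\lambda)}<\frac12$. In both cases,
\begin{equation}
Z_a(y)-Z_a(y')\le\mu\mathcal D\qquad(y<y').
\end{equation}
If $(y,y']$ contains no root of type $a$, the same bound holds for $B_a$. Otherwise, comparison with the first and last of these roots gives $B_a(y)\le\frac12+\mu\mathcal D$ and $B_a(y')\ge-\frac12-\mu\mathcal D$. Thus $\mathcal D\le1+2\mu\mathcal D$, which proves (a).

We record three consequences. By \eqref{eq:ends}, $|B_a|\le CK$ everywhere. Between the first and last roots of type $a$, $|B_a|\le C$. Finally,
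\begin{equation}\label{eq:envelope}
B_a=\bar B_a+O(1),\qquad\text{where }\bar B_a(y)=\sup_{y'\le y}B_a(y')\text{ is non-decreasing.}
\end{equation}

\subsection{An exact identity}

The functions $P_a=\frac12B_a^2-\frac1{24}$ and $\tilde P_a=\frac16B_a^3-\frac1{24}B_a$ are continuous, because $B_a$ only jumps from $\frac12$ to $-\frac12$. They satisfy $P_a'=B_aZ_a'$ and $\tilde P_a'=P_aZ_a'$.

Let $\chi_+$ be a smooth function equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$. Put $\chi_-=1-\chi_+$ and
\begin{equation}
I^\pm=\pm\int\chi_\pm\,\sigma\cdot B\,dy.
\end{equation}
For $f=\chi_+B$, we have
\begin{equation}
\int f\cdot(\mathsf R'*f)\,dy=\tfrac12B(\infty)\cdot\hat{\mathsf R}(0)B(\infty).
\end{equation}
Indeed, this is immediate for the step function $B(\infty)1_{y>0}$. The difference between $f$ and that step function is integrable, and it does not contribute because $\mathsf R'$ is odd and symmetric as a matrix. Multiplying \eqref{eq:full} by $\chi_\pm B$, integrating, and using \eqref{eq:ends}, we obtain
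\begin{equation}\label{eq:exact}
NI^\pm=\Delta^\pm-\frac{n-1}{24}-\sum_a\int\chi_+'P_a\,dy\mp\int\chi_\pm B\cdot\big(\mathsf R'*(\chi_\mp B)\big)\,dy.
\end{equation}

\subsection{Proof of (b)}

Put $Y=\log(N/K)-C_0$ with $C_0$ large, and choose $\eta_0$ so that $Y\ge2$. By \eqref{eq:full}, $Z'-N\sigma$ and its first two derivatives are $O(K)$. For $|y|\le Y+1$, it follows that
\begin{equation}\label{eq:dense}
Z_a'\ge\tfrac12N\sigma_a\ge cN\eE^{-|y|},\qquad|Z_a''|+|Z_a'''|\le CN\eE^{-|y|}.
\end{equation}
If $C_0$ is large enough, $Z_a$ increases by more than $2\sup|B_a|$ on each of $[-Y-1,-Y]$ and $[Y,Y+1]$. Both intervals then contain roots of type $a$, so $B_a$, $P_a$ and $\tilde P_a$ are $O(1)$ on $[-Y,Y]$.

Fix $\tau\in\{\delta,\frac32\}$, and suppose that $\psi$, $\psi'$ and $\psi''$ are bounded by $A\eE^{-\tau|y|}$. Two integrations by parts give
\begin{equation}
\int_{-Y}^Y\psi B_a\,dy=\bigg[\frac{\psi P_a}{Z_a'}-\Big(\frac\psi{Z_a'}\Big)'\frac{\tilde P_a}{Z_a'}\bigg]_{-Y}^Y+\int_{-Y}^Y\bigg(\frac1{Z_a'}\Big(\frac\psi{Z_a'}\Big)'\bigg)'\tilde P_a\,dy.
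\end{equation}
By \eqref{eq:dense}, this is $O(A\eE^{-\tau Y})$. Using $|B_a|\le CK$ outside $[-Y,Y]$, we conclude that
\begin{equation}\label{eq:osc}
\Big|\int\psi B_a\,dy\Big|\le CAK(K/N)^\tau.
\end{equation}

The last term of \eqref{eq:exact} is of this form with $\tau=\delta$ and $A=CK$, so it is $O(N\varrho)$. The preceding term is $O(1/N)$, since $\int\chi_+'P_a=-\int(\chi_+'/Z_a')'\tilde P_a$. Hence
\begin{equation}\label{eq:I}
I^\pm=\frac1N\Big(\Delta^\pm-\frac{n-1}{24}\Big)+O(\varrho).
\end{equation}
Finally, $S=-\int\sigma'\cdot B\,dy$, and $-\sigma_a'-(\chi_+-\chi_-)\sigma_a$ is $O(\eE^{-2|y|})$ together with its derivatives. By \eqref{eq:osc} with $\tau=\frac32$, $S=I^++I^-+O(\varrho)$.

\subsection{Proof of (c)}

If (c) fails, there is a sequence of real solutions with $N\to\infty$, $K\ge\eta N$ and $S\le o(N)$. By \eqref{eq:envelope}, $\int\sigma_a\,d\bar B_a=o(N)$ for each $a$. Along a subsequence, the uniformly bounded functions $B/N$ therefore converge locally uniformly to a constant vector.

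By \eqref{eq:full}, $Z'/N\to\sigma$ locally uniformly. It follows that $\Ns_a=Z_a-B_a$ increases on both sides of the origin, so there are roots of every type on both sides. Then $B(0)=O(1)$, and the constant vector is zero. By dominated convergence, every term in \eqref{eq:exact} other than $\Delta^\pm$ is now $o(N^2)$. This contradicts $K\ge\eta N$. \qed

\section{The transfer matrix of the loop model}\label{app:T}

We prove Theorem~\ref{thm:loop}(ii) for $\phi<\pi/2$. For $0<u\le\lambda\le\pi/2$, the matrix $\Tb(u)$ has non-negative entries. The positive groundstate of $\Hb$ is one of its eigenvectors, so the corresponding eigenvalue is its spectral radius. By Proposition~\ref{prop:Bethe},
\begin{equation}
T_0(u)=|\Lambda_1+\Lambda_2+\Lambda_3|(\ir\vartheta),\qquad\vartheta=\frac{2\pi u}{3\lambda}\in(0,2h].
\end{equation}
We write $\kappa$ for \eqref{eq:kappa} viewed as a function of $x$. Let $\mathcal S_a$ be the strip $(a-1)h<\Im x<ah$, and let $\ell(x)$ be the distance from $x$ to the lines $\Im x=h,2h$. In the estimates, $x$ lies in a small fixed disc around $\ir\vartheta$.

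\subsection{The main term}

Off the two lines, define $\Psi(x)=2\pi\ir\sum_a\int\sigma_a(x-y)B_a(y)\,dy$. We claim that
\begin{equation}\label{eq:strip}
|\Lambda_a|=|\kappa|^N\eE^{\Re\Psi}\qquad\text{in }\mathcal S_a,\quad a=1,2,3.
\end{equation}
Near the real axis, \eqref{eq:Lambda} and \eqref{eq:kappa} can be written as
\begin{equation}
\Lambda_1=\eE^{\ir\phi_1}\Big(\frac{\sin(\lambda-u)}{\sin\lambda}\Big)^N\eE^{-2\pi\ir\,\theta_1*d\Ns_1},\qquad\kappa=\frac{\sin(\lambda-u)}{\sin\lambda}\,\eE^{-2\pi\ir\,\theta_1*\sigma_1}.
\end{equation}
The second formula is checked by adding the two integrals
\begin{align*}
\log\frac{\sin(\lambda-u)}{\sin\lambda}&=-\int\frac{\sinh ut\,\sinh(\pi-2\lambda+u)t}{t\sinh\pi t}\,dt,\\
-2\pi\ir\,\theta_1*\sigma_1&=\int\frac{\sinh2ut\,\sinh(\pi-\lambda)t\,\sinh2\lambda t}{t\sinh\pi t\,\sinh3\lambda t}\,dt.
\end{align*}
By \eqref{eq:first}, $\Lambda_1\kappa^{-N}\eE^{-\Psi}$ is therefore a constant of modulus one in $\mathcal S_1$. The residue of $2\pi\ir\sigma_a$ at $\ir ah$ is $1$, so $\Psi$ jumps by $-2\pi\ir B_a$ when the line $\Im x=ah$ is crossed upwards away from a root. By \eqref{eq:ratio}, this changes $\Lambda_a$ into $\Lambda_{a+1}$, proving \eqref{eq:strip}.

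Suppose that $K\le\eta_0N$. The function $\sigma_a(x-y)-\sigma_a(y)(\chi_+(y)\eE^x+\chi_-(y)\eE^{-x})$ and its first two $y$-derivatives are $O(\ell^{-3}\eE^{-2|y|})$. By \eqref{eq:osc},
\begin{equation}\label{eq:Psi}
\Psi=\Psi_0+O(\varrho\,\ell^{-3}),\qquad\Psi_0(x)=2\pi\ir\,(I^+\eE^x-I^-\eE^{-x}).
\end{equation}
By \eqref{eq:I}, $\Re\Psi_0(\ir\vartheta)=-2\pi(I^++I^-)\sin\vartheta$ is the $1/N$ term of \eqref{eq:Tmain}, up to $O(\varrho)$.

\subsection{The other terms}

For $|\Im y|<h$, we have $\Re s(y)>0$ and hence $\Re r(y)\ge0$. The function $r$ is holomorphic and decays exponentially in a wider strip. By \eqref{eq:rankone} and \eqref{eq:envelope},
\begin{equation}
\Re Z_a'(y)\ge\int\Re s(y-y')\,d\Ns_{a-1}(y')-C\qquad(|\Im y|<h).
\end{equation}
If $K\le\eta_0N$, then by \eqref{eq:dense} each of $d\Ns_0$ and $d\Ns_1$ gives mass at least $cN$ to $[-1,1]$. We integrate vertically from the real axis and use \eqref{eq:ratio}. In $\mathcal S_a$, this gives
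\begin{equation}\label{eq:adjacent}
|\Lambda_{a\pm1}/\Lambda_a|\le C\quad\text{in every sector},\qquad|\Lambda_{a\pm1}/\Lambda_a|\le\eE^{-cN\ell}\quad\text{if }K\le\eta_0N.
\end{equation}

Two terms are not covered by \eqref{eq:adjacent}. The first is $\Lambda_1$ at $u=\lambda$, which vanishes. The second is $\Lambda_3$ for $0<u\le\lambda/2$. In that range, $\sin u/\sin\lambda\le(2+\beta)^{-1/2}$, and each of the $M_2\le N/3$ roots contributes a factor of modulus at most
\begin{equation}
\max\Big(1,\frac{\sin(2\lambda-u)}{\sin(\lambda-u)}\Big)=\max\Big(1,\beta+\frac{\sin u}{\sin(\lambda-u)}\Big)\le1+\beta.
\end{equation}
Since $(1+\beta)^{1/3}<(2+\beta)^{1/2}$ and $\kappa\ge1$, we get $|\Lambda_3|\le\eE^{-cN}\kappa^N$. This is negligible in \eqref{eq:Tmain} if $\eta_1\le\eta_0$ is small enough. Equations \eqref{eq:strip}, \eqref{eq:Psi} and \eqref{eq:adjacent} now prove \eqref{eq:Tmain} for $\vartheta\ne h,2h$.

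\subsection{The points $u=\lambda/2$ and $u=\lambda$}

Let $\vartheta=ah$ and $K\le\eta_1N$. In our disc, $\Lambda_a$ has no zeros, and it has simple poles at the points $x_j^a+\ir ah$. By \eqref{eq:adjacent}, the factor $1+\eE^{-2\pi\ir Z_a(x-\ir ah)}$ has no zeros off the line $\Im x=ah$. By \eqref{eq:BAE} and \eqref{eq:dense}, its zeros on the line are exactly these points, and they are simple. Hence
\begin{equation}
f=\log|\Lambda_a+\Lambda_{a+1}|-N\log|\kappa|-\Re\Psi_0
\end{equation}
is harmonic in the disc. By \eqref{eq:strip}, \eqref{eq:Psi} and \eqref{eq:adjacent},
\begin{equation}
|f|\le C\varrho\,\ell^{-3}+C(N\ell)^{-2}\le C\varrho\,\ell^{-3}.
\end{equation}
On a smaller concentric disc of radius $r_0$, the holomorphic function $\partial_xf$ is then $O(\varrho\,\ell^{-4})$. The maximum principle, applied to $((x-\ir\vartheta)^2-r_0^2)^4\,\partial_xf$, gives $\partial_xf=O(\varrho)$ on the disc of radius $r_0/2$. Integrating from $\ir\vartheta+\ir r_0/2$, we obtain $f(\ir\vartheta)=O(\varrho)$. This proves \eqref{eq:Tmain} at the two remaining points.

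\subsection{Sectors of large charge}

For $K\le\eta N$ with $\eta$ small, the upper bound in Theorem~\ref{thm:loop}(ii) follows from \eqref{eq:Tmain}. Let $K\ge\eta N$. The function $2\pi\ir\sigma_a$ is the logarithmic derivative of
\begin{equation}
b_a(x)=\frac{\sinh\frac12(x-\ir ah)}{\sinh\frac12(x+\ir ah)},
\end{equation}
and $\log|b_a(x-y)|\le-c\,\sigma_a(y)$ for $x$ in our disc and $y$ real. By \eqref{eq:envelope} and Proposition~\ref{prop:count}(c),
\begin{equation}
\Re\Psi=\sum_a\int\log|b_a(x-y)|\,d\bar B_a(y)+O(1+|\log\ell|)\le-cN+C(1+|\log\ell|).
\end{equation}
For $\vartheta\ne h,2h$, this bound, \eqref{eq:adjacent} and the estimate for $\Lambda_3$ give $T_0\le\eE^{-cN}\kappa^N$. For $\vartheta=ah$, we first average the subharmonic function $\log|(\Lambda_a+\Lambda_{a+1})\kappa^{-N}|$ over the disc, on which $\log\ell$ is integrable, and reach the same conclusion. \qed

\section{The $A_2^{(1)}$ RSOS models}\label{app:RSOS}

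We prove Theorem~\ref{thm:RSOS} by writing the RSOS spectrum as an alternating sum of twisted vertex spectra, in the manner of~\cite{PS}. The \emph{formal character} of a module is the formal sum of the joint eigenvalues of $(L_1,\dots,L_N)$, with multiplicities. It determines the composition factors, because the formal characters of the simple modules are linearly independent~\cite{Groj}. For a path of heights lifted to $\mathbb Z^3$, the \emph{content} of a step of type $a$ from $\nu$ is $\nu_a+1-a$. The \emph{weight} of a path with contents $c_j$ is $(q^{-2c_1},\dots,q^{-2c_N})$.

\subsection{Decomposition of the spectrum}

First let $q=\eE^{\ir\pi/p'}$. In the modular category of $s\ell(3)$ at level $p'-3$, with vector object $V$, the RSOS space is $\bigoplus_\nu\operatorname{Hom}(\nu,\nu\otimes V^{\otimes N})$, and $U$ is $\beta$ times the projector on $\Lambda^2V$~\cite{Pasquier}. This is a morphism space of the tube category. By the decomposition in~\cite[Equation (1.1)]{HK}, it is isomorphic to
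\begin{equation}\label{eq:tube}
\bigoplus_s\mathcal R_s,\qquad\mathcal R_s=\operatorname{Hom}(s,s\otimes V^{\otimes N}).
\end{equation}
Here $s$ runs over the heights, and each $\mathcal R_s$ is a module in which a strand travelling around the cylinder braids around the strand $s$. Up to normalisation, $L_j$ is thus the inverse double braiding of the $j$-th strand with those before it, which is diagonal on paths. After a rescaling of $\Omega$ on each summand, which does not affect $\Hb$, the formal character of $\mathcal R_s$ is the sum of the weights of the allowed paths from $s$ to $s+\frac N3(1,1,1)$.

By \eqref{eq:URSOS}, the entries of $qU_j$ lie in $\mathbb Q(q^2)$. Galois conjugation therefore gives the same decomposition whenever $q^2$ is a primitive $p'$-th root of unity, and so for every $p$.

By \eqref{eq:segments}, the twist
\begin{equation}\label{eq:twist}
\eE^{\ir\phi_a}=(-1)^{N-m_a}q^{-m_a-1-2(s_a-a)}
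\end{equation}
makes the $a$-th segment equal to $(q^{-2(s_a+i-a)})_{i=1}^{m_a}$. The formal character of an induced module is the shuffle product of its segments. That of $\mathsf V(\mb,\phib)$ is thus the sum of the weights of \emph{all} lattice paths from $s$ to $s+\mb$.

Let $\rho=(1,0,-1)$, and let $\widehat W$ be generated by the permutations and by the translations in $p'$ times the root lattice. Suppose that a path, shifted by $\rho$, meets a reflecting hyperplane of $\widehat W$. Reflecting the rest of the path at the first such point preserves all contents modulo $p'$, and hence the weight. The reflection principle~\cite{GZ} gives, first for formal characters and then for composition factors,
\begin{equation}\label{eq:alt}
[\mathcal R_s]=\sum_{w\in\widehat W}\operatorname{sgn}(w)\,[\mathsf V(\mb_w,\phib_w)],\qquad\mb_w=\tfrac N3(1,1,1)+w(s+\rho)-(s+\rho).
\end{equation}
The twist $\phib_w$ is given by \eqref{eq:twist}, and terms with a negative occupation number are omitted. For $w\ne1$, we have $\|\mb_w\|^2\ge2$.

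\subsection{The lowest level}

Adding a constant to all the $\phi_a$ does not change $\Hb$. By Section~\ref{sec:loop}, a vertex sector with any real twist is therefore, after a cyclic relabelling, isospectral to a loop module with $\phi=(\phi_1-\phi_2)/2$ and with an additional phase for a vacancy that crosses the seam. The diagonal entries of this loop matrix are real and independent of the twist. Replacing its off-diagonal entries by upper bounds for their moduli cannot decrease the largest real part of an eigenvalue of $-\Hb$. We use this Perron--Frobenius comparison twice.

For $w\ne1$, we compare with the untwisted module. By Theorem~\ref{thm:vertex}, all eigenvalues in these terms have real part at least
\begin{equation}\label{eq:others}
Ne_\infty+\frac{2\pi v_F}N\Big(\frac p{2p'}-\frac16-o(1)\Big).
\end{equation}

For $w=1$, the numbers $\eE^{\ir\phi_a}$ are three distinct $p'$-th roots of unity, up to a common factor, and each such triple occurs for some $s$. Two of the three roots are not neighbours on the circle. A cyclic relabelling makes them the colours $1$ and $2$, so that $|\alpha|\le2\cos(2\pi/p')$. All eigenvalues in these terms thus have real part at least $E_*$, the groundstate energy of $\stan_{N,0,N/3}$ at $\phi=2\pi/p'$. The value $E_*$ occurs when the three roots are consecutive. By Theorem~\ref{thm:loop}(i),
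\begin{equation}
E_*=Ne_\infty+\frac{2\pi v_F}N\Big(\frac2{pp'}-\frac16\Big)+O(N^{-1-\delta}).
\end{equation}
Since $p\ge3$, this lies below \eqref{eq:others} for large $N$. The eigenvalue $E_*$ is therefore not cancelled in \eqref{eq:alt}, and $E_0=E_*$ for the RSOS chain. \qed

\end{document}
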